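\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\MM}{\mathbf M}
\newcommand{\FF}{\mathbf F}
\newcommand{\Liso}{\mathbf L_{\rm iso}}
\newcommand{\LAP}{\mathbf L_{\rm AP}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
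\newcommand{\tr}{\operatorname{tr}}
\title[Simon--Smith min-max in higher dimensions]{%
Simon--Smith min-max in higher dimensions \\
recovery --- width --- loss of topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider the min-max problem for families of hypersurfaces that may be
deformed only by ambient isotopies. In dimension three this is the theory
of Simon and Smith. We prove that in every higher dimension, and for any
number of parameters, its width equals the Almgren--Pitts width, provided
both sides of each nondegenerate slice are connected and carry the
fundamental group. The same holds for the levels of a self-indexing Morse
function on any closed manifold. When the width is positive, every
minimizing sequence therefore has slices converging to an embedded minimal
hypersurface of optimal regularity. The proof is a recovery theorem for
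families. The topology of a slice is stored near a skeleton of codimension
two and in a bounded number of small balls, and these sets are collapsed
last. Metrics on spheres show that min-max over hyperspheres can be forced
to produce arbitrarily large Betti numbers, and that the two widths can
differ in dimension three.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}
A hypersphere that grows out of a point, crosses a Riemannian sphere, and
shrinks to another point must become large on the way. One tries to make
the largest slice as small as possible while all slices stay embedded and
keep their topology. The comparison surfaces of regularity theory are made
by cutting and pasting, and so leave this class. The problem is whether the
restricted construction produces a minimal hypersurface in dimensions above
three, and whether that hypersurface remembers the topology of the slices.
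We answer the first question positively and the second negatively.

The min-max theory of Almgren and Pitts \cite{Pitts}, completed by Schoen
and Simon \cite{SS}, allows arbitrary homotopies of cycles and works in
every dimension. Simon and Smith allowed only isotopies and found an
embedded minimal two-sphere in every Riemannian three-sphere \cite{Smith}.
Their method was developed by Colding and De Lellis \cite{CD}, with genus
bounds by De Lellis and Pellandini \cite{DP} and Ketover \cite{Ketover}.
Families with several parameters underlie the recent theorems of Wang and
Zhou on minimal spheres \cite{WZ1,WZ2}. This theory rests on the
three-dimensional theorem of Meeks, Simon and Yau \cite{MSY}. For that
reason De Lellis and Tasnady describe it as not feasible in higher
dimensions, and admit changes of topology in their own construction
\cite[Introduction]{DT}. The higher-dimensional versions known to us, by
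Ko \cite{Ko} and by Wang, Wang and Zhou \cite{WWZ}, use group actions to
reduce the dimension.

There are related comparisons between variational problems. White showed
that minimizing area among homotopic maps of a manifold of dimension at
least three reduces to a homological problem \cite{White}. His theorem
concerns one map at a time, and the maps need not be embeddings. Chambers
and Liokumovich replace a one-parameter sweepout by the levels of a Morse
function at almost no cost in area \cite{CL}, without prescribing the
topology of those levels. Dey identified the Almgren--Pitts and
Allen--Cahn widths \cite{Dey}. We compare the Almgren--Pitts width with
the width of one prescribed family under isotopies, with no symmetry
assumption.

Our recovery formulation follows the work of Reiter and von der Mosel on elastic
knots \cite{RvM}. Their recovery theorem \cite[Theorem A.1]{RvM} shows
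that an isotopy class and its relaxation have the same infimum, so that
no energy is lost in the limit. Its mechanism \cite[Lemma A.2]{RvM} is to
store the prescribed topology, however complicated, at a place where
scaling makes it cheap, and to choose the scale only after the complexity
is known. Our construction for area and for whole families resembles this. Hiding
topology in a lower-dimensional skeleton is also the principle behind
\cite{White}, and pushing onto skeleta goes back to Federer and Fleming
\cite{FF}. We further use the shifted grids of Kolmogorov and Ostrand
\cite{Ostrand}, a radial squeezing like the one in \cite[Section 7]{CD},
and a patching of nearby cycles related to those in \cite{Pitts,GL}.

Theorem~\ref{thm:main} gives the equality of widths and the min-max
theorem. It follows from the recovery estimate of
Proposition~\ref{prop:recovery}. Theorem~\ref{thm:closure} turns that
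estimate into uniform approximation of families of cycles by isotopic
families. Corollary~\ref{cor:spheres} treats the standard families of
hyperspheres. Theorem~\ref{thm:example} shows that the genus bounds have
no analogue for Betti numbers, and that the restriction on the dimension
is sharp.

\section{The setting and the deformation tools}\label{sec:setting}

\subsection{Sweepouts, two widths, and the main claim}
Throughout, $M$ is a closed connected smooth Riemannian manifold of
dimension $n+1\ge3$. We write $\area$ for $n$-dimensional Hausdorff
measure and $|E|$ for volume. Let $\CC$ be the space of sets of finite
perimeter, modulo null sets, with the distance $|E\sd E'|$. Let $\ZZ$ be
the space of their boundaries modulo two, with the flat topology. This is
the component of zero in the space of $n$-cycles modulo two. The map
$\partial:\CC\to\ZZ$ is a double covering whose deck transformation takes
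complements, and $\CC$ is contractible \cite[Section 5]{MN21}.

The perimeter measure of $E$ is $\|\partial E\|$, and its total mass is
$\MM(\partial E)$. Convergence in the metric $\FF$ means flat convergence
together with convergence of the associated varifolds. It is equivalent to
flat convergence together with convergence of the masses
\cite[Section 2.1]{Pitts}.

Fix a compact parameter set $X\subset\R^N$ and a closed, possibly empty,
subset $Z$. We assume that $(X,Z)$ is homeomorphic to a pair of finite
cubical complexes.

\begin{definition}\label{def:sweepout}
A \emph{sweepout} is a family $(\Sigma_x)_{x\in X}$ of compact subsets of
$M$ with finite area and the following properties.
\begin{enumerate}
\item[(S1)] The set $\{(x,y):y\in\Sigma_x\}$ is closed.
\item[(S2)] With respect to area, almost every $y\in\Sigma_x$ is
\emph{regular}. This means that in some coordinate cylinder about $y$ the
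sets $\Sigma_{x'}$, for $x'$ near $x$, are graphs of smooth functions
depending continuously on $x'$ in $C^1$.
\item[(S3)] The chain $\Phi(x)$ modulo two defined by $\Sigma_x$ belongs
to $\ZZ$. The map $\Phi$ is $\FF$-continuous and vanishes on $Z$.
\end{enumerate}
\end{definition}

A \emph{deformation} is a family $\varphi_x=\varphi_{x,1}$, where the
$\varphi_{x,s}$ are diffeomorphisms of $M$ depending smoothly on
$(x,s)\in\R^N\times[0,1]$, and $\varphi_{x,0}=\Id$. Compositions and
inverses of deformations are deformations, and deformations carry
sweepouts to sweepouts. A deformation is \emph{admissible} if
$\varphi_{x,s}=\Id$ for $x\in Z$. The Simon--Smith width is
\[
 \Liso=\inf_{\varphi\text{ admissible}}\ \max_{x\in X}\
                         \area\varphi_x(\Sigma_x).
\]

For the second width, call a sequence of $\FF$-continuous maps
$\Psi_j:X\to\ZZ$ a \emph{competing sequence} if there are homotopies
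$H_j:[0,1]\times X\to\ZZ$ from $\Phi$ to $\Psi_j$, continuous in the flat
topology, with $\sup_{[0,1]\times Z}\MM(H_j)\to0$. The Almgren--Pitts
width is
\[
 \LAP=\inf_{(\Psi_j)}\ \limsup_{j\to\infty}\ \max_{x\in X}\MM(\Psi_j(x)).
\]
A sequence of admissible deformations gives a competing sequence. Hence
$\LAP\le\Liso$.

By a \emph{minimal hypersurface of optimal regularity} we mean a
stationary integral $n$-varifold whose support is a smooth embedded
hypersurface outside a closed set of Hausdorff dimension at most $n-7$.
That set is empty for $n\le6$, and multiplicities are allowed. We use the
following form of the theorem of Almgren, Pitts, Schoen and Simon
\cite{Pitts,SS}; for continuous families see \cite{MN14,MN16}.
\begin{quote}
(AP) Suppose $\LAP>0$, and let $(\Psi_j)$ be a competing sequence with
$\max_X\MM(\Psi_j)\to\LAP$. Along a subsequence there are $x_j\in X$ such
that the varifolds of $\Psi_j(x_j)$ converge to a minimal hypersurface of
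optimal regularity and mass $\LAP$.
\end{quote}

A \emph{chamber} of $\Sigma_x$ is a component of $M\setminus\Sigma_x$. A
connected open set or connected hypersurface is \emph{full} if its
fundamental group maps onto $\pi_1(M)$.

\begin{theorem}[No loss of width]\label{thm:main}
Let $n\ge3$, and let $(\Sigma_x)$ be a sweepout of one of the following
kinds.
\begin{enumerate}
\item[(A)] For every $x\notin Z$, the slice $\Sigma_x$ has exactly two
chambers, and both are full.
\item[(B)] $X=h(M)$, $Z=\partial X$ and $\Sigma_x=h^{-1}(x)$, where $h$
is a Morse function and some regular level of $h$ has a full component.
\end{enumerate}
Then $\Liso=\LAP$. Suppose this number is positive, and let $\varphi^j$
be any admissible deformations with
$\max_X\area\varphi^j_x(\Sigma_x)\to\Liso$. Then along a subsequence there
are $x_j\in X$ such that $\varphi^j_{x_j}(\Sigma_{x_j})$ converges, as a
varifold, to a minimal hypersurface of optimal regularity and mass
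$\Liso$.
\end{theorem}

Heegaard surfaces of three-manifolds have the property in (A). In a simply
connected manifold every smooth closed connected hypersurface has it, and
every Morse function satisfies (B). On an arbitrary $M$, condition (B)
holds for self-indexing Morse functions. Indeed, the level between the
indices one and two bounds a handlebody that carries $\pi_1(M)$.

A competing cycle usually has no topological resemblance to $\Sigma_x$.
To prove $\Liso\le\LAP$ we must imitate it by an isotopic copy of
$\Sigma_x$, continuously in $x$. We do this one simplex at a time, and we
allow the imitation to fail on a few simplices at each parameter. The next
lemma keeps these failures apart.

\subsection{Shifted grids in the parameter space}
\begin{lemma}\label{lem:grid}
Let $X_1,\ldots,X_k\subset\R^N$ be compact, and let $\mathcal O_i$ be a
cover of $X_i$ by open subsets of $\R^N$. There are closed sets
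$I_1,\ldots,I_k\subset\R$ at positive mutual distances and, for each $i$,
finitely many smooth functions $\chi_{ia}:\R^N\to[0,1]$ with the following
properties. Put $X_{ia}=X_i\cap\{\chi_{ia}=1\}$.
\begin{enumerate}
\item For fixed $i$ the supports of the $\chi_{ia}$ are disjoint, and each
lies in a member of $\mathcal O_i$.
\item If $x\in X_i\setminus\bigcup_aX_{ia}$, some coordinate of $x$ lies
in $I_i$.
\item For fixed $j$, each $X_{ia}$ meets at most $2^N$ of the sets
$X_{jb}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\ell>0$ so that, for every $i$, each closed cube of side $\ell$
meeting $X_i$ lies in a member of $\mathcal O_i$. The $i$th grid is the
standard grid of side $\ell$, translated by $(i\ell/k)(1,\ldots,1)$. Let
$I_i$ be the closed $\ell/(3k)$-neighborhood of
$i\ell/k+\ell\mathbb Z$. For each cube of the $i$th grid that meets $X_i$,
take a cutoff supported in its interior and equal to one at those of its
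points which have no coordinate in $I_i$. An open cube of one grid meets
at most $2^N$ open cubes of another.
\end{proof}

We say that $i$ is \emph{active at $x$} if a coordinate of $x$ lies in
$I_i$. At most $N$ indices are active at any point, however large $k$ is.

\subsection{Moving one arc past the others}
The hypothesis $n\ge3$ enters only through the following standard fact.
\begin{lemma}\label{lem:arc}
Let $n\ge3$ and let $W\subset M$ be open. Let $\alpha,\gamma:[-1,1]\to M$
be smooth embeddings that agree outside a compact interval
$J\subset(-1,1)$. Suppose their restrictions to $J$ are homotopic in $W$
with fixed endpoints. Let $\Xi$ be a finite union of compact smooth arcs
disjoint from both images. Then there is an ambient isotopy $\theta_s$,
compactly supported in $W\setminus\Xi$, with $\theta_1\circ\alpha=\gamma$.
\end{lemma}
\begin{proof}
Enlarge $J$ slightly, and take a smooth homotopy that is stationary near
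the ends of $J$ and near the times $0$ and $1$. Perturb it generically,
keeping it fixed near these sets. A double point at one time, or a meeting
with $\Xi$, imposes $n+1\ge4$ equations on three variables. A zero of the
tangent vector imposes $n+1$ equations on two variables. By transversality
none of these occurs. We obtain an isotopy of embeddings whose moving part
stays in $W\setminus\Xi$. Extend its velocity to a time-dependent vector
field supported near the track of that part, and integrate
\cite[Chapters 3 and 8]{Hirsch}.
\end{proof}

\subsection{Collapses that barely increase length}
A \emph{collapse} is a smooth family of maps $F_s:M\to M$, $0\le s\le1$,
such that $F_0=\Id$ and $F_s$ is a diffeomorphism for $s<1$. Suppose that
all $F_s$ are $\lambda$-Lipschitz and that $dF_1$ has rank at most $n-1$
on a Borel set $D$. At points of $D$, the Jacobian of $F_s$ on any
$n$-plane is then $O(1-s)$. The area formula gives
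\begin{equation}\label{eq:collapse}
 \area F_s(\Sigma)\le\lambda^n\area(\Sigma\setminus D)
                         +c\,(1-s)\area(\Sigma)
\end{equation}
for every rectifiable set $\Sigma$. The constant $c$ depends only on
bounds for the derivatives of the collapse. In particular it is uniform
over compact smooth families of collapses. Any finite amount of area
placed in $D$ can thus be removed by choosing $s$ afterwards.

\begin{lemma}\label{lem:collapse}
Let $\lambda>1$.
\begin{enumerate}
\item There are $R>1$ and $r_0>0$ with the following property. For
$p\in M$ and $0<r\le r_0$ there is a $\lambda$-Lipschitz collapse
$F^{p,r}_s$, supported in $\overline B(p,Rr)$ and moving points by at most
$2r$, such that $F^{p,r}_1$ is constant on $B(p,r)$.
\item Let $K$ be the $(n-1)$-skeleton of a smooth triangulation, let $U'$
be a neighborhood of $K$, and let $r>0$. There is a $\lambda$-Lipschitz
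collapse $F_s$, supported in $U'$ and moving points by at most $r$, such
that $dF_1$ has rank at most $n-1$ on an open set $U$ with
$K\subset U\subset U'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For small $\vartheta>0$ choose a smooth $\psi:[0,\infty)\to[0,2]$ with
$\psi(t)=t$ on $[0,1]$, with $-\vartheta\le\psi'\le1$, and with $\psi=0$
on some interval $[R,\infty)$. In a Euclidean space consider
\begin{equation}\label{eq:radial}
 v\longmapsto v-sr\,\psi(|v|/r)\,v/|v|.
\end{equation}
Its radial derivative lies in $[1-s,1+\vartheta]$, and its tangential
stretch lies in $[1-s,1]$. It equals $(1-s)v$ for $|v|\le r$ and moves
points by at most $2r$. Using it in normal coordinates at $p$ proves (1).

Next let $S$ be an embedded submanifold, $S_0\subset S$ a compact set, and
$\chi\in C_c^\infty(S;[0,1])$ equal to one near $S_0$. In the normal disk
at $p\in S$ apply \eqref{eq:radial} with $s\chi(p)$ in place of $s$ and
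with a small radius $r'$. Radial maps commute with normal parallel
transport, and the derivative of $\chi$ contributes at most
$2r'|\nabla\chi|$ to the differential. The normal exponential map distorts
lengths by a factor $1+O(r')$ on the support. We obtain a collapse with
Lipschitz constant $1+\vartheta+O(r')$ and displacement at most $2r'$. Its
final map sends a neighborhood of $S_0$ into $S$.

For (2), argue by induction on the skeleta $K_d$, starting with
$K_{-1}=\emptyset$ and the identity. Suppose $F^{d-1}_1$ has rank at most
$d-1$ on an open set $U_{d-1}\supset K_{d-1}$. Choose an open set $V$ with
$K_{d-1}\subset V\Subset U_{d-1}$. Apply the preceding construction to the
union $S$ of the open $d$-simplices, with $S_0=K_d\setminus V$. For small
$r'$ the resulting collapse $G_s$ is supported in $U'$ and maps $V$ into
$U_{d-1}$. Put $F^d_s=F^{d-1}_s\circ G_s$. Its final map has rank at most
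$d$ on $V$ and near $S_0$, hence near $K_d$. There are $n$ steps. Give
each factor Lipschitz constant at most $\lambda^{1/n}$ and displacement at
most $r/n$.
\end{proof}

\section{Reading a family of cycles on one triangulation}\label{sec:pattern}
In a triangulation of $M$, \emph{simplex} will mean a closed simplex of
dimension $n+1$, and \emph{face} one of dimension $n$. We describe a cycle
by telling each simplex on which side of the cycle it should lie. This
assignment cannot be continuous in the parameter everywhere. We arrange
that, at each parameter, it is undefined only inside $N$ small balls.

\begin{proposition}\label{prop:pattern}
Given $\varepsilon,r,\Lambda>0$, there is $\delta>0$, depending only on
these numbers, $M$ and $N$, with the following property. Let
$\Psi:X\to\ZZ$ be $\FF$-continuous and let $Y\subset X$ be closed, with
\begin{equation}\label{eq:data}
 \MM(\Psi)\le\Lambda\ \text{ on }X,\qquad \MM(\Psi)<\delta\ \text{ on }Y.
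\end{equation}
Then there are a smooth triangulation with simplices of diameter less than
$r$, sets $I_1,\ldots,I_k$ as in Lemma~\ref{lem:grid}, points
$p_1,\ldots,p_k\in M$, and, for each simplex $\sigma$, a compact set
$X_\sigma\subset X$ and a continuous map $\Omega_\sigma:X_\sigma\to\CC$
with $\partial\Omega_\sigma=\Psi$, such that the following holds.
\begin{enumerate}
\item[(P1)] If $x\in X\setminus X_\sigma$, then $\sigma\subset B(p_i,2r)$
for some $i$ active at $x$.
\item[(P2)] $|\Omega_\sigma(x)|>|M|/2$ for $x\in X_\sigma\cap Y$.
\item[(P3)] $\sum_{\sigma:\,x\in X_\sigma}
|\sigma\setminus\Omega_\sigma(x)|\le\varepsilon$ for every $x$.
\item[(P4)] Call the common face of $\sigma$ and $\sigma'$ \emph{cut at
$x$} if $x\in X_\sigma\cap X_{\sigma'}$ and
$\Omega_\sigma(x)\ne\Omega_{\sigma'}(x)$. The faces cut at $x$ have total
area at most $\MM(\Psi(x))+\varepsilon$.
\end{enumerate}
\end{proposition}
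\begin{proof}
\emph{Step 1: the constants.}
Fix a smooth triangulation whose closed vertex stars have diameter less
than $r$. Let $p_1,\ldots,p_k$ be its vertices and $b_i$ their barycentric
coordinates. Put $u_i=\min\{1,(n+2)b_i\}$. The sets $\{u_i=1\}$ cover $M$.
Let $L\ge1$ be a common Lipschitz constant of the $u_i$. Choose first
$\kappa\in(0,1)$ and then $0<\eta<\min\{1,|M|/4,\varepsilon/k\}$ so that
\begin{equation}\label{eq:constants}
 12k^2\kappa(\Lambda+1)+(k^2+k)L\eta/\kappa
                     +6\cdot2^Nk^2L\eta\le\varepsilon.
\end{equation}
For $E,E'\in\CC$ set
\[
 d(E,E')=|E\sd E'|+\sup\left\{
 \Bigl|\int f\,d\|\partial E\|-\int f\,d\|\partial E'\|\Bigr|:
 |f|\le1,\ \operatorname{Lip}f\le1\right\}.
\]
By the isoperimetric inequality there is $\delta>0$ such that every
element of $\ZZ$ of mass less than $\delta$ bounds a set $\Omega$ with
$d(\Omega,M)<\eta$.

\emph{Step 2: polyhedral samples.}
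Call a set polyhedral if it is a union of simplices of a linear
subdivision of the fixed triangulation. Such sets are dense for $d$.
Indeed, the indicator of $E\in\CC$ is an $L^1$ limit of smooth functions
whose total variations tend to $\MM(\partial E)$. Linear interpolation on
fine, uniformly nondegenerate subdivisions keeps both properties. The
coarea formula then gives superlevel sets converging to $E$ with
convergent perimeters. Their perimeter measures converge weakly, so $d$
tends to zero.

Near each $x_0\in X$ choose a continuous lift $\Omega$ of $\Psi$ and a
polyhedral set $P$ with $d(P,\Omega(x_0))<\eta$. By $\FF$-continuity this
inequality persists on a neighborhood of $x_0$. If $x_0\in Y$, choose the
lift so that $P=M$ is allowed, and take this $P$. If $x_0\notin Y$, take
the neighborhood disjoint from $Y$. Apply Lemma~\ref{lem:grid} to $k$
copies of $X$ with this cover, and discard the empty sets $X_{ia}$. We
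obtain polyhedral sets $P_{ia}$ and continuous lifts $\Omega_{ia}$ with
\begin{equation}\label{eq:sample}
 d(P_{ia},\Omega_{ia}(x))<\eta\qquad(x\in X_{ia}).
\end{equation}
Moreover $P_{ia}=M$ whenever $X_{ia}$ meets $Y$. If $X_{ia}$ meets
$X_{jb}$, exactly one of $P_{ia}\sd P_{jb}$ and its complement has volume
less than $2\eta$. Call that set $E_{ia,jb}$.

\emph{Step 3: seams of small area.}
Choose $t_{ia}\in(0,1)$ so that the level $S_{ia}=\{u_i=t_{ia}\}$ meets
every $\partial P_{jb}$ in a set of zero area, and
\begin{align}
 \|\partial P_{ia}\|\bigl(\{|u_i-t_{ia}|<2\kappa\}\bigr)
       &\le12\kappa(\Lambda+1),\label{eq:shell}\\
 \sum_{(j,b):\,X_{jb}\cap X_{ia}\ne\emptyset}
       \area(S_{ia}\cap E_{ia,jb})&\le6\cdot2^NkL\eta.\label{eq:seam}
\end{align}
The first requirement excludes countably many values. The mean over
$t_{ia}$ of each left side is at most one third of the right side. For
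\eqref{eq:shell} this is Fubini's theorem. For \eqref{eq:seam} it is the
coarea formula together with Lemma~\ref{lem:grid}(3). Hence a suitable
value exists. The required triangulation is a common subdivision in which
all $P_{ia}$ and all $D_{ia}=\{u_i\ge t_{ia}\}$ are unions of simplices.

\emph{Step 4: the sides.}
Let $X_\sigma$ consist of those $x$ that belong to $\bigcup_aX_{ia}$ for
every $i$ with $\sigma\cap\supp u_i\ne\emptyset$. This set is compact, and
Lemma~\ref{lem:grid}(2) gives (P1). For $x\in X_\sigma$, the \emph{index}
of $\sigma$ is the least $i$ such that $x\in X_{ia}$ and
$\sigma\subset D_{ia}$ for some $a$. It exists because some $u_i$ equals
one at an interior point of $\sigma$. The pair $(i,a)$ is locally constant
on $X_\sigma$. Define
\[
 \Omega_\sigma(x)=\begin{cases}
 \Omega_{ia}(x),&\sigma\subset P_{ia},\\
 M\setminus\Omega_{ia}(x),&\text{otherwise}.\end{cases}
\]
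Property (P2) follows from \eqref{eq:sample}, since $P_{ia}=M$ in that
case. Also $\sigma\setminus\Omega_\sigma(x)\subset
P_{ia}\sd\Omega_{ia}(x)$. The sum in (P3) is therefore at most $k\eta$.

\emph{Step 5: the area of the cut faces.}
Fix $x$ and put $\mu=\|\Psi(x)\|$. Consider only those $i$ for which
$x\in X_{ia}$ for some $a$, and omit $a$ from the notation. Replacing both
$P_i$ and $\Omega_i$ by their complements does not change any
$\Omega_\sigma(x)$. We may thus assume that all $\Omega_i(x)$ agree, so
that $E_{i,j}=P_i\sd P_j$.

A cut face between simplices of indices $i<j$ lies in $S_i$. It therefore
belongs to neither $\partial P_i$ nor $\partial P_j$. Since it is cut, it
lies in $E_{i,j}$. By \eqref{eq:seam}, such faces have total area at most
$6\cdot2^Nk^2L\eta$.

The sets $G_i=D_i\setminus\bigcup_{j<i}D_j$ are disjoint. A cut face
between two simplices of index $i$ lies in
$\partial P_i\cap\overline{G_i}$. Put
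$T=\bigcup_j\{|u_j-t_j|<\kappa\}$. The function
$(1-L\kappa^{-1}\dist(\cdot,G_i))_+$ vanishes outside $G_i\cup T$. Testing
\eqref{eq:sample} with it gives
\[
 \|\partial P_i\|(\overline{G_i})\le\mu(G_i)+\mu(T)+L\eta/\kappa.
\]
Testing with a cutoff of $|u_j-t_j|$ between $\kappa$ and $2\kappa$, and
using \eqref{eq:shell}, gives
\[
 \mu(T)\le k\bigl(12\kappa(\Lambda+1)+L\eta/\kappa\bigr).
\]
Sum over $i$. Then \eqref{eq:constants} yields (P4).
\end{proof}

\section{Recovering the family by ambient isotopies}\label{sec:recovery}

\subsection{Marked chambers and the recovery estimate}
Let $(\Sigma_x)$ be a sweepout, and let $\Psi$ and $Y$ be as in
Proposition~\ref{prop:pattern}. We need to specify which chamber of
$\Sigma_x$ will imitate which side of $\Psi(x)$. Put
\[
 \widehat X=\{(x,\Omega)\in X\times\CC:\ \partial\Omega=\Psi(x),
       \text{ and }|\Omega|>|M|/2\text{ if }x\in Y\}.
\]
\begin{definition}\label{def:marking}
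A \emph{marking} assigns to each $(x,\Omega)\in\widehat X$ a full chamber
$A(x,\Omega)$ of $\Sigma_x$, subject to two conditions.
\begin{enumerate}
\item[(M1)] The set $\{(x,\Omega,y):y\in A(x,\Omega)\}$ is open in
$\widehat X\times M$.
\item[(M2)] For $x\notin Y$, some regular point of $\Sigma_x$ has
$A(x,\Omega)$ on one side and $A(x,M\setminus\Omega)$ on the other.
\end{enumerate}
\end{definition}
A deformation transports a marking together with the sweepout.

\begin{proposition}\label{prop:recovery}
Let $n\ge3$. Given $\varepsilon,\Lambda>0$, there is $\delta>0$ with the
following property. Let $(\Sigma_x)$ be a sweepout, let $\Psi:X\to\ZZ$ be
$\FF$-continuous, and let $Y\subset X$ be closed. Assume
\eqref{eq:data}, and let $A$ be a marking. Then there is a deformation
$\varphi$ such that
\begin{align}
 \area\varphi_x(\Sigma_x)&\le\MM(\Psi(x))+\varepsilon
                    &&(x\in X),\label{eq:area}\\
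 |\Omega\setminus\varphi_x(A(x,\Omega))|&\le\varepsilon
                    &&((x,\Omega)\in\widehat X).\label{eq:volume}
\end{align}
\end{proposition}
The proof occupies the rest of this section. Areas may become very large
during the construction. They are estimated only in the last two
subsections.

\subsection{Constants, plates, and cores}
Put $\varepsilon'=\varepsilon/4$. Choose $\lambda>1$ with
\begin{equation}\label{eq:lambda}
 (\lambda^{n(3N+1)}-1)(\Lambda+\varepsilon')\le\varepsilon',
\end{equation}
and let $R,r_0$ be given by Lemma~\ref{lem:collapse}(1). Set
$r_j=3^{j+1}r$ for $1\le j\le3N$. Here $r$ is so small that
$r_{3N}\le r_0$ and any $3N$ balls of radius $Rr_{3N}$ have total volume
less than $\varepsilon'$. Proposition~\ref{prop:pattern}, applied with
$\varepsilon',r,\Lambda$, supplies $\delta$, the triangulation, and the
maps $\Omega_\sigma$. By (P2) the chamber
\[
 A_\sigma(x)=A(x,\Omega_\sigma(x))
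\]
is defined for all $x\in X_\sigma$.

Let $K$ be the $(n-1)$-skeleton. Choose a neighborhood $U'$ of $K$ of
volume less than $\varepsilon'$, and take $F_s$ and $U$ from
Lemma~\ref{lem:collapse}(2).

For each face $\tau$, the compact set $\tau\setminus U$ lies in the
interior of a smooth disk in the open face. Thicken a slightly larger disk
in the normal direction. This gives a smooth embedding, the \emph{plate}
of $\tau$, with coordinates
\[
 (y,t)\in\R^n\times\R,\qquad |y|\le2,\quad|t|\le1.
\]
Its slice $t=0$ lies in the open face, and its two halves lie in the
adjacent open simplices. Its \emph{middle} is the part $|y|<1$,
$|t|<1/2$. We arrange that $\tau\setminus U$ lies in the middle. Taking
the plates thin ensures four further properties.
\begin{itemize}
\item The plates are disjoint.
\item Their total volume is less than $\varepsilon'$.
\item The part $1\le|y|\le2$ of each plate lies in $U$.
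\item Every slice $t=\text{const}$ of the plate of $\tau$ has area
strictly less than $\area\tau$.
\end{itemize}
Let $\alpha_\tau(t)$, $|t|\le1$, be the central arc $y=0$ of the plate.

Let $v_\sigma$ be the barycenter of $\sigma$. The \emph{core} $Q_\sigma$
is the set where all barycentric coordinates of $\sigma$ are at least a
small positive number. We take this number so small that $Q_\sigma$
contains the two compact subsets of the open simplex formed by
\begin{equation}\label{eq:core}
 \begin{gathered}
 \text{the points of $\sigma\setminus U$ outside the middles of the
 plates,}\\
 \text{the points of $\sigma$ in the parts $|t|\ge1/2$ of the plates.}
 \end{gathered}
\end{equation}
The arc $\alpha_\tau$ crosses $\tau$ transversally. After decreasing the
number again, $\alpha_\tau$ therefore consists of an initial subarc in one
adjacent core, an open subarc outside all cores, and a terminal subarc in
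the other adjacent core.

\subsection{Placing the cores in their chambers}\label{sub:cores}
For $x_0\in X_\sigma$ choose a point of $A_\sigma(x_0)$. By (M1), a small
ball about that point lies in $A_\sigma(x)$ for all $x\in X_\sigma$ near
$x_0$. Apply Lemma~\ref{lem:grid} to the sets $X_\sigma$ and these
neighborhoods. We obtain cutoffs $\chi_{\sigma a}$, compact sets
$X_{\sigma a}$, and points $q_{\sigma a}$ that belong to $A_\sigma(x)$ for
all $x\in X_{\sigma a}$. Since each point is chosen in a ball, we can take
them distinct from one another and from all barycenters. Put
$X'_\sigma=\bigcup_aX_{\sigma a}$.

Choose an ambient isotopy $\theta^{\sigma a}_s$ that carries $v_\sigma$ to
$q_{\sigma a}$ and fixes all $v_{\sigma'}$ and $q_{\sigma'b}$ with
$\sigma'\ne\sigma$. Let $\Theta_x$ be the composition, in a fixed order,
of all the maps $\theta^{\sigma a}_{\chi_{\sigma a}(x)}$. This is a
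deformation. For each $\sigma$, at most one of its factors differs from
the identity at a given $x$. Hence $\Theta_x(v_\sigma)=q_{\sigma a}$ for
$x\in X_{\sigma a}$.

By (M1) and compactness, $v_\sigma$ has a neighborhood that $\Theta_x$
maps into $A_\sigma(x)$ for all $x\in X'_\sigma$. A radial isotopy inside
each open simplex gives a diffeomorphism $c_0$ carrying every $Q_\sigma$
into that neighborhood. Replace the slices and marked chambers by their
preimages under $\Theta_x\circ c_0$, keeping their names. We now have
\begin{equation}\label{eq:placed}
 Q_\sigma\subset A_\sigma(x)\qquad(x\in X'_\sigma).
\end{equation}

\subsection{Making the central arcs cross as prescribed}\label{sub:arcs}
Let $\tau$ be the common face of $\sigma$ and $\sigma'$, and put
$X_\tau=X'_\sigma\cap X'_{\sigma'}$. Two continuous lifts of $\Psi$ agree
on an open and closed set. Thus being cut is a locally constant property
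on $X_\tau$.

Fix $x_0\in X_\tau$, and let $W$ be the complement of all cores
$Q_{\sigma''}$ with $x_0\in X'_{\sigma''}$. By \eqref{eq:placed}, each of
these cores lies in a chamber of $\Sigma_{x_0}$. In dimension at least
three, removing a core from a connected open set that contains it changes
neither connectedness nor the fundamental group. Hence, for every full
chamber $A$, the set $A\cap W$ is connected and its fundamental group maps
onto $\pi_1(W)\cong\pi_1(M)$.

Choose a compact interval $J$ with $\alpha_\tau(J)\subset W$ such that the
two remaining pieces of $\alpha_\tau$ lie in $A_\sigma(x_0)$ and
$A_{\sigma'}(x_0)$, respectively. This is possible by \eqref{eq:placed}.
If $\tau$ is not cut at $x_0$, these chambers agree. We join the ends of
$\alpha_\tau|_J$ inside $A_\sigma(x_0)\cap W$. If $\tau$ is cut, then
$x_0\notin Y$ by (P2). We join the ends by a path in $W$ that meets
$\Sigma_{x_0}$ only at the regular point of (M2), and crosses there
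transversally. In either case, inserting a loop in $A_\sigma(x_0)\cap W$
makes the new path homotopic in $W$ to $\alpha_\tau|_J$. After smoothing
we have a curve $\gamma$, equal to $\alpha_\tau$ outside $J$, with the
following property at $x=x_0$:
\begin{equation}\label{eq:crossing}
 \begin{gathered}
 \text{if $\tau$ is not cut at $x$, then $\gamma$ misses $\Sigma_x$;}\\
 \text{otherwise it meets $\Sigma_x$ once, transversally, at a regular
 point.}
 \end{gathered}
\end{equation}

By (S1) and (S2), property \eqref{eq:crossing} persists for all curves
$C^1$-close to $\gamma$ and all $x\in X_\tau$ in an open neighborhood
$O$ of $x_0$. Shrink $O$ so that it misses every compact set
$X'_{\sigma''}$ not containing $x_0$. Apply Lemma~\ref{lem:grid} to the
sets $X_\tau$ and these neighborhoods. We obtain cutoffs $\chi_{\tau a}$,
compact sets $X_{\tau a}$, curves $\gamma_{\tau a}$, and open sets
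$W_{\tau a}$. Put $X'_\tau=\bigcup_aX_{\tau a}$.

There are finitely many curves. Perturb their modified parts slightly so
that each $\gamma_{\tau a}$ is embedded and misses all $\alpha_{\tau'}$
and $\gamma_{\tau'b}$ with $\tau'\ne\tau$. Lemma~\ref{lem:arc} gives an
isotopy $\theta^{\tau a}_s$, supported in $W_{\tau a}$, that carries
$\alpha_\tau$ to $\gamma_{\tau a}$ and fixes all those other curves
pointwise. Let $\Theta'_x$ be the composition, in a fixed order, of the
maps $\theta^{\tau a}_{\chi_{\tau a}(x)}$. As before,
\[
 \Theta'_x\circ\alpha_\tau=\gamma_{\tau a}\qquad(x\in X_{\tau a}).
\]
Moreover $\Theta'_x$ fixes $Q_{\sigma''}$ whenever $x\in X'_{\sigma''}$.
Indeed, a nontrivial factor at $x$ comes from a point $x_0$ whose
neighborhood $O$ contains $x$. Then $x_0\in X'_{\sigma''}$, so the support
of that factor misses $Q_{\sigma''}$.

Replace the slices and marked chambers by their preimages under
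$\Theta'_x$. Property \eqref{eq:placed} is retained. Property
\eqref{eq:crossing} now holds for $\alpha_\tau$ itself, for every
$x\in X'_\tau$.

\subsection{Widening the arcs to whole plates}
Use (S1), (S2), the implicit function theorem, and the compactness of the
sets $X'_\tau$. They give $\rho_0\in(0,1)$ and $c_1<\infty$ with the
following property. For $x\in X'_\tau$, the part of $\Sigma_x$ in the tube
$|y|\le\rho_0$ of the plate of $\tau$ is empty if $\tau$ is not cut. If
$\tau$ is cut, this part is a graph $t=f_{\tau,x}(y)$ with
$|\nabla f_{\tau,x}|\le c_1$.

Cut off the vector field $-y\cdot\partial_y$ inside each plate, leaving it
unchanged on the middle. For $0<\rho<\rho_0$, its flow at time
$\log(1/\rho)$ is a diffeomorphism $c_\rho$. It is supported in the
plates, preserves $t$, and equals $(y,t)\mapsto(\rho y,t)$ on their
middles. Put $\Sigma'_x=c_\rho^{-1}(\Sigma_x)$.

Call $\sigma$ \emph{settled at $x$} if $x\in X'_\tau$ for every face
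$\tau$ of $\sigma$. Let $z\in\sigma\setminus U$, where $\sigma$ is
settled. If $z$ is not in the middle of a plate, then
$c_\rho(z)\in Q_\sigma$ by \eqref{eq:core}. Hence $z\notin\Sigma'_x$ by
\eqref{eq:placed}. If $z$ is in the middle of the plate of $\tau$ and
$z\in\Sigma'_x$, then $\tau$ is cut and $z$ lies on the graph
\[
 t=f_{\tau,x}(\rho y),\qquad |y|<1.
\]
As $\rho\to0$, these graphs approach slices $t=\text{const}$ in $C^1$,
uniformly in $x$. Fix $\rho$ so that each has area at most $\area\tau$.
Let $\mathcal E_x$ be the union of the simplices not settled at $x$.
Property (P4) gives
\begin{equation}\label{eq:visible}
 \area\bigl(\Sigma'_x\setminus(U\cup\mathcal E_x)\bigr)
                    \le\MM(\Psi(x))+\varepsilon'.
\end{equation}
We have no useful estimate inside $U\cup\mathcal E_x$. However,
$\sup_X\area\Sigma'_x$ is finite, and this will suffice.

\subsection{Collapsing the remainder last}
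Lemma~\ref{lem:grid} has been used three times: for the indices $i$ of
Proposition~\ref{prop:pattern}, for the simplices, and for the faces.
Attach to these three kinds of indices the centers $p_i$, $v_\sigma$ and
$\alpha_\tau(0)$.

Suppose $\sigma$ is not settled at $x$. Then one of three things happens.
\begin{itemize}
\item $x\notin X_{\sigma^*}$, where $\sigma^*$ is $\sigma$ or an adjacent
simplex.
\item $x\in X_{\sigma^*}\setminus X'_{\sigma^*}$ for such a simplex.
\item $x\in X_\tau\setminus X'_\tau$ for a face $\tau$ of $\sigma$.
\end{itemize}
By (P1) and Lemma~\ref{lem:grid}(2), in each case $\sigma$ lies within
distance $3r$ of the center of an index that is active at $x$.

Number the pairs consisting of a kind of index and a coordinate $x_l$ by
$j=1,\ldots,3N$. Fix such a pair, and let $\nu$ run through the indices of
that kind, with centers $z_\nu$. Choose smooth functions
$\beta_\nu:\R\to[0,1]$ with disjoint supports and $\beta_\nu=1$ on
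$I_\nu$. Let $C^j_{x,s}$ be the composition over $\nu$ of the maps
\[
 F^{z_\nu,r_j}_{s\beta_\nu(x_l)}
\]
from Lemma~\ref{lem:collapse}(1). At most one factor is nontrivial. Define
\[
 C_{x,s}=C^{3N}_{x,s}\circ\cdots\circ C^1_{x,s}\circ F_s.
\]
This is a smooth family of $\lambda^{3N+1}$-Lipschitz collapses.

The rank of $dC_{x,1}$ is at most $n-1$ on $U$, because of the factor
$F_1$. On $\mathcal E_x$ the differential vanishes. To see this, take a
point within $3r$ of $z_\nu$, where $x_l\in I_\nu$, and let $j$ be the
corresponding pair. The factors applied before $C^j_{x,1}$ move the point
by at most
\[
 r+2(r_1+\cdots+r_{j-1})=r_j-8r.
\]
It therefore arrives in $B(z_\nu,r_j)$, where $C^j_{x,1}$ is constant.

Apply \eqref{eq:collapse} with $D=U\cup\mathcal E_x$. By
\eqref{eq:visible} and \eqref{eq:lambda},
\[
 \area C_{x,s}(\Sigma'_x)\le\MM(\Psi(x))+2\varepsilon'
                    +c\,(1-s)\sup_X\area\Sigma'_x.
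\]
All the topology has been put in place by now, and the last factor is a
fixed finite number. Choose $s<1$ so that the last term is below
$\varepsilon'$. Then
\[
 \varphi_x=C_{x,s}\circ c_\rho^{-1}\circ(\Theta'_x)^{-1}
                       \circ c_0^{-1}\circ\Theta_x^{-1}
\]
is a deformation of the original sweepout satisfying \eqref{eq:area}.

For \eqref{eq:volume}, remove from $M$ the set $U'$, the plates, and the
at most $3N$ closed balls $\overline B(z_\nu,Rr_j)$ belonging to the
nontrivial factors at $x$. These balls contain $\mathcal E_x$. The removed
volume is at most $3\varepsilon'$. A remaining point $z$ lies in the core
of a settled simplex $\sigma$. It belongs to the transported chamber
$A_\sigma(x)$ by \eqref{eq:placed}, and all later maps fix it. Hence
$z\in\varphi_x(A(x,\Omega))$ if $\Omega_\sigma(x)=\Omega$. In the other
case $\sigma\cap\Omega=\sigma\setminus\Omega_\sigma(x)$ up to a null set.
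By (P3), these sets have total volume at most $\varepsilon'$. This proves
\eqref{eq:volume} and Proposition~\ref{prop:recovery}.\qed

\section{Equality of the widths and its consequences}\label{sec:widths}

\subsection{Restoring the boundary condition}\label{sub:boundary}
Let $\varphi$ be a deformation and $\varepsilon>0$. The maps
$\varphi_{x,s}$, for $x\in X$, have a common Lipschitz constant $c_2$. By
(S3), any sufficiently small neighborhood $O$ of $Z$ in $X$ satisfies
$c_2^n\area\Sigma_x<\varepsilon$ for $x\in O$. Choose a smooth
$\zeta:\R^N\to[0,1]$ with $\zeta=0$ on $Z$ and $\zeta=1$ on
$X\setminus O$. The isotopies $\varphi_{x,s\zeta(x)}$ define an admissible
deformation. It agrees with $\varphi$ outside $O$, and its slices over $O$
have area less than $\varepsilon$.

\subsection{Proof of Theorem~\ref{thm:main}}
Fix $\varepsilon>0$, put $\Lambda=\LAP+\varepsilon$, and take $\delta$
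from Proposition~\ref{prop:recovery}. Choose a competing sequence with
$\max_X\MM(\Psi_j)\le\Lambda$ for large $j$. Lift the homotopy
$H_j-\Phi$ to $\CC$, starting from the empty set. Over $Z$ the lifted sets
have uniformly small perimeter. The isoperimetric inequality and
continuity along the homotopy show that they also have small volume. For
one large $j$ we thus obtain $\Psi=\Psi_j$ and a continuous map
$x\mapsto E_x\in\CC$ with
\begin{equation}\label{eq:lift}
 \partial E_x=\Psi(x)-\Phi(x),\qquad
 \MM(\Psi(x))<\delta\ \text{ and }\ |E_x|<|M|/2\quad(x\in Z).
\end{equation}
It remains to find a marking.

\emph{Case} (A). A closed set of zero area can be avoided by a small
perturbation of any path whose ends lie outside it. Thus for $x\in Z$ the
slice has one chamber, and this chamber is full. For $x\notin Z$ the slice
separates $M$, so $\Phi(x)\ne0$. A set bounded by $\Phi(x)$ has no
perimeter in either chamber, so it is one of the two chambers. In
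particular these lie on opposite sides of every regular point.

Take $Y=Z$. For $(x,\Omega)\in\widehat X$, the set $\Omega\sd E_x$ is
bounded by $\Phi(x)$. If $x\in Z$, it equals $M$ by \eqref{eq:lift}. In
all cases it agrees almost everywhere with a full chamber, which we call
$A(x,\Omega)$. Condition (M2) was just verified. For (M1), take a small
closed ball in $A(x_0,\Omega_0)$. By (S1) it lies in a single chamber of
$\Sigma_x$ for nearby $x$. By continuity of $\Omega\sd E_x$, that chamber
is $A(x,\Omega)$.

\emph{Case} (B). The sets $\Omega_x=\{h<x\}\sd E_x$ form a continuous lift
of $\Psi$. Their volume is below $|M|/2$ at the left end of $X$ and above
$|M|/2$ at the right end. Let $\Gamma$ be a full component of a regular
level $h^{-1}(b)$, and choose $a>0$ so that $[b-2a,b+2a]$ contains no
critical value. The gradient flow carries $\Gamma$ to full components
$\Gamma_t$ of the levels in this interval.

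Reparametrize $\Psi$ and $\Omega_x$ so that they are constant to the left
of $b-a$ and to the right of $b+a$. This does not change the maximal mass.
Put $Y=X\setminus(b-a,b+a)$. Then $\widehat X$ consists of the pairs
$(x,\Omega_x)$ with $x>b-a$ and the pairs $(x,M\setminus\Omega_x)$ with
$x<b+a$. Mark the first by the component of $\{h<x\}$ containing
$\Gamma_{b-2a}$. Mark the second by the component of $\{h>x\}$ containing
$\Gamma_{b+2a}$. These chambers are full. Condition (M1) holds because a
compact path in a chamber stays in a chamber for nearby $x$. Condition
(M2) holds at every point of $\Gamma_x$.

In both cases Proposition~\ref{prop:recovery} and
Section~\ref{sub:boundary} give $\Liso\le\LAP+2\varepsilon$. Hence
$\Liso=\LAP$. A minimizing sequence of admissible deformations is
therefore a competing sequence whose maximal masses tend to $\LAP$. The
second assertion follows from (AP).\qed

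\subsection{The closure of an isotopy class of families}
The same estimate recovers every continuous family of cycles in the
homotopy class, whether or not it is nearly optimal.
\begin{theorem}\label{thm:closure}
Let $n\ge3$ and let $(\Sigma_x)$ satisfy {\rm(A)}. Let $\Psi:X\to\ZZ$ be
$\FF$-continuous and homotopic to $\Phi$ relative to $Z$ in the flat
topology. Then there are admissible deformations $\varphi^j$ with
\[
 \max_{x\in X}\FF\bigl(\varphi^j_x(\Sigma_x),\Psi(x)\bigr)
                                      \longrightarrow0.
\]
\end{theorem}
\begin{proof}
Now $\Psi=0$ and $E_x=\emptyset$ on $Z$, so \eqref{eq:lift} holds for
every $\delta$. Use the marking of Case (A), and apply
Proposition~\ref{prop:recovery} with $\varepsilon=1/j$. In
Section~\ref{sub:boundary} choose the neighborhood $O_j$ so that
$\MM(\Psi)<1/j$ on it. Over $O_j$ both cycles then have mass less than
$1/j$. Outside $O_j$, apply \eqref{eq:volume} to both sides of $\Psi(x)$.
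The flat distance between the two cycles is at most $2/j$, and
\eqref{eq:area} holds.

If the conclusion failed, it would fail along a subsequence and parameters
$x_j\to x$. The cycles $\varphi^j_{x_j}(\Sigma_{x_j})$ converge to
$\Psi(x)$ in the flat topology. The upper limit of their masses is at most
$\MM(\Psi(x))$. By lower semicontinuity the masses converge, so the
convergence holds in $\FF$. This contradicts the $\FF$-continuity of
$\Psi$.
\end{proof}

\subsection{Families of hyperspheres}
For $1\le p\le n+2$, let $X_p$ be the quotient of $S^{p-1}\times[-1,1]$ by
$(v,t)\mapsto(-v,-t)$, smoothly embedded in some $\R^N$. Let $Z_p$ be the
subset $|t|=1$. With $\R^p\subset\R^{n+2}$, put
\[
 \Sigma_{[v,t]}=\{y\in S^{n+1}:v\cdot y=t\}.
\]
For $n=2$ these are the four families used to find minimal two-spheres.
\begin{corollary}\label{cor:spheres}
Let $n\ge3$, and give $S^{n+1}$ any smooth metric. For each
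$1\le p\le n+2$, the Simon--Smith width of this family equals its
Almgren--Pitts width. It is the mass of a nonzero minimal hypersurface of
optimal regularity, which is a varifold limit of smoothly embedded
standard $n$-spheres.
\end{corollary}
\begin{proof}
Condition (A) holds. After any admissible deformation, some slice of the
path $t\mapsto[v,t]$ bisects the volume. The isoperimetric inequality
makes the width positive. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The equality of widths needs a hypothesis on the fundamental group. Let
$X$ be a point, let $Z$ be empty, and let $\Sigma$ consist of two parallel
coordinate $n$-tori in a flat $(n+1)$-torus. There are two chambers, but
they are not full. Here $\LAP=0$, whereas $\Liso>0$ because each component
is nonzero in homology. We make no assertion about sweepouts satisfying
neither (A) nor (B), or about boundary slices of positive area.
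\end{remark}

\section{When the limit forgets the topology of the slices}\label{sec:example}
In dimension three, min-max over spheres produces spheres. We show that in
higher dimensions it can be forced to produce something else. Call a
closed connected hypersurface $\Gamma\subset S^{n+1}$ a \emph{splitting}
if the closure of each side has a Morse function that is constant, maximal
and regular on the boundary and has only critical points of index at most
$n-1$. The standard products $S^q\times S^{n-q}$, $1\le q\le n-1$, are
splittings, and so are their connected sums. Splittings thus have
arbitrarily large Betti numbers. The relation between this index bound and
mean convexity, used in Step 1 below, is classical \cite{LM}.

\begin{theorem}\label{thm:example}
Let $n\ge2$ and let $\Gamma\subset S^{n+1}$ be a splitting. There is a
smooth metric for which $\Gamma$, with multiplicity one, is the only
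nonzero stationary integral $n$-varifold of mass at most $\area\Gamma$.
For the one-parameter family of hyperspheres in this metric,
$\LAP=\area\Gamma$. Moreover:
\begin{enumerate}
\item If $n\ge3$, then $\Liso=\area\Gamma$, and every minimizing sequence
has slices converging, along a subsequence, to $\Gamma$. If $\Gamma$ is
not a sphere, every embedded minimal hypersphere has area greater than
$\Liso$.
\item If $n=2$ and $\Gamma$ has positive genus, then $\Liso>\LAP$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix a metric $g_\Gamma$ on $\Gamma$, with total area $a$.

\emph{Step 1: two caps that contain no stationary varifold.}
On one side let $f$ be the given Morse function. Choose a metric $g_0$
equal to $df^2+g_\Gamma$ on a collar of the boundary. In Morse coordinates
at each critical point, choose $g_0$ constant and such that all
eigenvalues of $\nabla^2f$ are $-1$ or $n+1$. At least two of them are
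positive. Hence $\nabla^2f$ has positive trace on every hyperplane near
the critical points.

Put $g=e^{2(bf-b')}g_0$, with constants $b,b'>0$. On a hyperplane $P$ with
$df|_P=0$, the trace of the Hessian of $f$ for $g$ is a positive multiple
of $\tr_P\nabla^2_{g_0}f+nb|df|_{g_0}^2$. For large $b$ we obtain
\begin{equation}\label{eq:convex}
 \tr_P\nabla^2f>0\qquad\text{whenever }df|_P=0.
\end{equation}
On the collar, $g=dt^2+w(t)^2g_\Gamma$, with $w$ strictly increasing
toward the boundary. Choose $b'$ so large that $w<1/2$ there and all
levels of $f$ have area less than $a$. Do the same on the other side.

Given an integer $D\ge1$ and a small $\eta>0$, join the two caps by a
cylinder with metric $dt^2+w(t)^2g_\Gamma$. Choose $w$ so that
\[
 w(t)=1-\eta t^2\quad(|t|\le D+1),\qquad tw'(t)<0\quad(t\ne0).
\]
This defines a metric on $S^{n+1}$ with $\Gamma=\{t=0\}$ and
$\area\Gamma=a$. The hypersurface $\Gamma$ is totally geodesic. Extend $f$
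along each half of the cylinder as a function of $t$ with nonzero
derivative. Then \eqref{eq:convex} holds on $S^{n+1}\setminus\Gamma$.

On a compact subset of one side, $e^{cf}$ has a Hessian with positive
trace on all hyperplanes if $c$ is large. Testing stationarity with its
gradient shows that every nonzero stationary varifold has support meeting
$\Gamma$.

\emph{Step 2: small mass confines the support.}
Let $V\ne0$ be stationary and integral, with mass at most $a$. By the
monotonicity formula, a ball of radius $1/2$ centered on its support in
$\{|t|\le D\}$ carries mass at least $m_0>0$. The constant $m_0$ depends
only on $g_\Gamma$, provided $\eta$ is small in terms of $D$. Fix
$D>a/m_0$. Then the support misses one of the slices $t=1,\ldots,D$ and
one of the slices $t=-1,\ldots,-D$. The parts of $V$ beyond those slices
are stationary and miss $\Gamma$, so they vanish. Hence $V$ is supported
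in $\{|t|\le D\}$.

\emph{Step 3: uniqueness for small $\eta$.}
Suppose that for a sequence $\eta_j\to0$ there are such varifolds $V_j$
different from $\Gamma$. By Allard's compactness theorem \cite{Allard}, a
subsequence converges to a nonzero stationary integral varifold
$V_\infty$ in the product $\Gamma\times\R$. It has compact support and
mass at most $a$.

Testing with $t\,\partial_t$ shows that its tangent planes are horizontal.
Testing with $\phi(t)\xi$, where $\xi$ is a vector field on $\Gamma$,
shows that its weight is the product of area on $\Gamma$ and a measure on
$\R$. Integrality makes that measure a sum of unit point masses. The mass
bound leaves exactly one. Thus $V_\infty$ is a single slice of
multiplicity one.

By monotonicity the supports converge as well. Allard's regularity theorem
\cite{Allard} shows that, for large $j$, the varifold $V_j$ is a smooth
graph of multiplicity one over that slice, converging to it in $C^1$.
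These graphs satisfy a Poincar\'e inequality with a uniform constant. The
covariant derivative of $w\,\partial_t$ is $w'\Id$. Testing stationarity
with $w\,\partial_t$ and $tw\,\partial_t$ therefore gives
\[
 \int_{V_j}t=0,\qquad
 \int_{V_j}w\,|\nabla^{V_j}t|^2=2n\eta_j\int_{V_j}t^2.
\]
For large $j$ the Poincar\'e inequality forces $t=0$ on $V_j$, a
contradiction. Fix a sufficiently small $\eta$.

\emph{Step 4: the widths.}
The levels in the two caps and the slices of the cylinder form an
$\FF$-continuous path of boundaries of maximal mass $a$. It lifts to a
path from $\emptyset$ to $S^{n+1}$. Since $\CC$ is contractible, it is
homotopic to the family of hyperspheres relative to the endpoints. Thus
$\LAP\le a$, and $\LAP>0$ by the isoperimetric inequality. By (AP) and
Step 3, $\LAP=a$.

Assertion (1) now follows from Theorem~\ref{thm:main} and Step 3. For
$n=2$, the theorem of Simon and Smith says that $\Liso$ is the mass of a
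union of embedded minimal two-spheres with integer multiplicities
\cite{Smith,CD,DP}. If $\Gamma$ has positive genus, Step 3 shows that this
mass exceeds $a$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:example} concerns the hypersurfaces that realize the
first width. It does not exclude minimal hyperspheres of larger area in
the same metric.
\end{remark}

\section*{Use of language models}
This paper was written by a language model.

\end{document}
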